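\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\arccosh}{\operatorname{arccosh}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[The Canham Problem for any Topology and Codimension]{The Canham Problem for any Topology and Codimension\\ in Euclidean and Hyperbolic Space}
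\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kusner and McGrath proved that the bending energy $\Wcal$ has a minimizer among surfaces in $\R^3$ of any given genus and isoperimetric ratio. We extend this to every closed surface, orientable or not, in every Euclidean or hyperbolic space in which it embeds. The area is arbitrary, and so is the spanned volume, provided it is less than that of the round sphere. The minimizers are embedded and have $\Wcal<8\pi$. They are smooth in dimension three and of class $C^{3,\alpha}$ in general, and we show that they need not be of class $C^4$. The non-orientable comparison surfaces are made by attaching catenoidal bridges and a minimal M\"obius band to a perturbed branched double cover of the sphere.
\end{abstract}
\maketitle

\section{Introduction}
\label{S:intro}

Canham \cite{Canham} modeled a red blood cell as a surface of least bending energy with given area and volume. In $\R^3$ such a surface exists for every genus and every isoperimetric ratio in $(0,1)$. This was proved by Kusner-McGrath \cite{KM}, completing work of Schygulla \cite{Schygulla}, Keller-Mondino-Rivi\`ere \cite{KMR}, Mondino-Scharrer \cite{MS} and Scharrer \cite{Scharrer}. The degeneration of these minimizers is studied in \cite{KL2,SSW}, a constraint on total mean curvature is treated in \cite{SW}, and the unconstrained minimizers of large genus are identified in \cite{HH}.

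The existence theory with a volume constraint has been confined to orientable surfaces in $\R^3$. Without constraints, minimizers are known in every codimension for orientable surfaces \cite{Simon,Kusner,BK}, and in codimension at least two for the projective plane \cite{LY} and the Klein bottle \cite{BHM}. This suggests the following question:
\begin{center}
\emph{Can the Canham problem be solved for every closed surface,\\ in every dimension in which that surface embeds?}
\end{center}

Let $N$ be $\R^n$ or $\Hyp^n$, where $n\geq3$, and let $\kappa\in\{0,-1\}$ be its curvature. For a closed surface $S\subset N$ with mean curvature vector $H_N$, set
\begin{align}
\label{EW}
\Vol(S):=\min\{\Mass(T):\partial T=S\},\qquad \Wcal(S):=\frac14\int_S|H_N|^2d\sigma_N+\kappa\Area(S).
\end{align}
Here $T$ ranges over compactly supported three-dimensional flat chains modulo two, and $\Mass$ is the mass. When $n=3$, $\Vol(S)$ is the enclosed volume. Let $V_*(a)$ be the volume of the totally geodesic round three-ball in $N$ whose boundary has area $a$.

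\begin{theorem}
\label{TMain}
Let $\Sigma$ be a closed connected surface, orientable if $n=3$, and let $a>0$ and $0<V<V_*(a)$. Among all $C^2$ embedded surfaces $S\subset N$ diffeomorphic to $\Sigma$ with $\Area(S)=a$ and $\Vol(S)=V$, the energy $\Wcal$ attains its minimum, and the minimum is less than $8\pi$.

Every minimizer is of class $W^{4,p}$ for all $p<\infty$, hence $C^{3,\alpha}$ for all $\alpha<1$. It is smooth outside a closed set of Hausdorff dimension at most one, and this set is empty if $n=3$.
\end{theorem}

For $N=\R^3$ this is the theorem of \cite{KM}, since $(V/V_*(a))^2=36\pi V^2/a^3$ there. By the classical isoperimetric inequality when $n=3$, and by Almgren's \cite{Almgren} in $\R^n$, the only surfaces left out by the condition $V<V_*(a)$ are round spheres.

One would like the minimizers to be smooth everywhere in every dimension. This is false, for a topological reason.

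\begin{theorem}
\label{TSharp}
Let $n=4$, let $\chi(\Sigma)$ be odd, and fix $a>0$. There are arbitrarily small $V>0$ for which no minimizer in Theorem \ref{TMain} is of class $C^4$, and the infimum over smooth embedded surfaces with the same constraints is not attained. For $\Sigma=\RP^2$ this holds for all sufficiently small $V$.
\end{theorem}

The proof of Theorem \ref{TMain} requires unconstrained minimizers of every topological type, so we obtain these along the way.

\begin{theorem}
\label{TFree}
Let $\Sigma$ be a closed connected surface, orientable if $n=3$. The infimum of $\Wcal$ over immersions $\Sigma\to\R^n$ is less than $8\pi$ and is attained by a smooth embedding.
\end{theorem}

\subsection*{Outline of the method}
\phantom{ab}
\nopagebreak

As in \cite{KM}, we first need surfaces with $\Wcal<8\pi$ that are close to a round sphere of multiplicity two. For orientable $\Sigma$ we use the surfaces of \cite{KM}, which consist of two spheres joined by catenoidal bridges. Such surfaces are always orientable. For non-orientable $\Sigma$ we start instead from the branched cover $z\mapsto z^2$ of the sphere. Separating its sheets by a distance $\eps$ in $\R^4$ lowers the energy by a multiple of $\eps^2$. The two sheets have the same orientation, so a bridge between them is a non-orientable handle, and it costs only $o(\eps^2)$. A branch point can be replaced by a M\"obius band at still smaller cost.

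The existence proof follows the scheme of Simon \cite{Simon}. We cut off any topology that concentrates at a point, and then rule out concentration with the connected sum inequality of Kusner \cite{Kusner} and Bauer-Kuwert \cite{BK}. Mondino-Scharrer \cite{MS} adapted that inequality to the isoperimetric constraint in $\R^3$.

Two further difficulties arise in higher codimension. The functional $\Vol$ need not be differentiable, and Alexandrov's theorem is not available to show that the constraints are independent. We deal with both by deforming a surface together with one minimal filling, using the second variation when the first one vanishes. The conormal of the filling then appears as a force in the Euler-Lagrange equation. In the setting of Theorem \ref{TSharp} this conormal cannot be continuous.

\subsection*{Outline of the paper}
\phantom{ab}
\nopagebreak

Section \ref{Snotation} collects background results and rewrites the two constraints as a single one. The comparison surfaces are built in Section \ref{Sdouble} and the connected sums in Section \ref{Ssum}. Sections \ref{Sreg} and \ref{Scpt} treat regularity and compactness, and the three theorems are proved in Section \ref{Sproof}. An appendix contains the elliptic estimates.

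\section{Notation and conventions}
\label{Snotation}

We write $N=(\Ball,\omega^2|dx|^2)$, where either $\Ball=\R^n$ and $\omega=1$, or $\Ball$ is the unit ball and $\omega=2/(1-|x|^2)$. The symbols $\Area$, $\Vol$ and $\Mass$ refer to the metric of $N$. All other quantities are Euclidean unless they carry a subscript $N$. Closed surfaces are connected.

By conformal invariance, $\Wcal(S)=\frac14\int_S|H|^2d\sigma$, and we use this formula for all surfaces in $\R^n$. For closed $S$ we also use
\[
\Ecal(S):=\frac12\int_S|A^\circ|^2d\sigma=\Wcal(S)-2\pi\chi(S),
\]
where $A^\circ$ is the trace-free second fundamental form. The measure $|A^\circ|^2d\sigma$ is M\"obius invariant. Inverting a closed surface at one of its points of multiplicity one lowers $\Wcal$ by $4\pi$. We fix a smooth function $\zeta:\R\to[0,1]$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$.

\subsection*{Weak immersions and varifolds}
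\phantom{ab}
\nopagebreak

A \emph{weak immersion} is a map $f\in W^{2,2}\cap W^{1,\infty}(\Sigma,\R^n)$ with $|df(\xi)|\geq c|\xi|$ almost everywhere, for some $c>0$. Mollification approximates it by smooth immersions, with convergence of the varifolds and of $\Wcal$. If $\Wcal(f)<8\pi$ then $f$ is injective \cite{LY,KL}. We identify an injective weak immersion with its image and call it \emph{weakly embedded}.

We recall some consequences of the monotonicity formula \cite[Section 1]{Simon}, \cite[Appendix]{KS}. A compactly supported integral two-varifold $\mu$ with $H\in L^2$ satisfies
\begin{align}
\label{Eupper}
\mu(B_r(x))\leq C\Wcal(\mu)r^2,\qquad 1\leq\Theta(\mu,x)\leq\Wcal(\mu)/4\pi\qquad(x\in\spt\mu),
\end{align}
where $\Theta$ is the density. A closed surface $S$ satisfies
\begin{align}
\label{Elower}
|S\cap B_r(x)|\geq cr^2/\Wcal(S)\qquad\text{if }x\in S\not\subset B_r(x).
\end{align}
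The last bound follows by summing $\pi\leq C(\rho^{-2}|S\cap B_\rho|+\Wcal(S\cap B_\rho))$ over about $r/2\rho$ disjoint balls centered on $S$, with $\rho$ a small multiple of $r/\Wcal(S)$.

An integral varifold determines a flat chain modulo two, and is called \emph{cyclic} if this chain has no boundary. We use the following two theorems.

\begin{theorem}[White {\cite[Theorem 3.3]{White09}}]
\label{TWhite}
If cyclic integral varifolds converge with locally bounded first variation, then their chains converge in the flat topology to the chain of the limit. In particular the limit is cyclic.
\end{theorem}

\begin{theorem}[Bi-Zhou \cite{BZ}]
\label{TBZ}
There is $\gamma=\gamma(n)>0$ with the following property. Let $\mu$ be an integral two-varifold in $B_r(x)$ with $H\in L^2$ and $x\in\spt\mu$. Suppose that $\mu(B_r(x))\leq(1+\gamma)\pi r^2$ and $\int_{B_r(x)}|H|^2d\mu\leq\gamma$. Then there is a conformal, $2$-bi-Lipschitz $W^{2,2}$ map from the disc $D_r$ into $\spt\mu$ whose image contains $\spt\mu\cap B_{r/2}(x)$.
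\end{theorem}

For arguments like the next one, compare \cite{RS} and \cite[Lemma 2.6]{HH}.

\begin{lemma}
\label{Lsurface}
Let $\mu\neq0$ be a cyclic integral two-varifold with compact connected support and $\Wcal(\mu)<8\pi$. Then all its tangent cones are planes of multiplicity one, and $\mu$ is the varifold of a conformally parametrized, weakly embedded closed surface.
\end{lemma}

\begin{proof}
A tangent cone is stationary and cyclic, and has density less than two everywhere. Its link is a geodesic network \cite{AA}. The number of arcs at a point of the link, counted with multiplicity, is even and less than four. So the link is a union of great circles, and there is only one.

Theorem \ref{TBZ} therefore applies at every point of $\spt\mu$. The transition maps between the resulting charts are conformal or anticonformal, and so define a smooth structure.
\end{proof}

\subsection*{The constraint}
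\phantom{ab}
\nopagebreak

Fix $a>0$. For a weak immersion $f$ into $\R^n$, the function $t\mapsto\Area(tf)$ is defined for those $t>0$ with $tf(\Sigma)\subset\Ball$. It has positive derivative and increases from $0$ to $\infty$. In the hyperbolic case, the divergence holds because $|z|^{-2}$ is not locally integrable in the plane.

\begin{definition}
Let $\lambda(f)>0$ be determined by $\Area(\lambda(f)f)=a$, and set $\Vcal(f):=\Vol(\lambda(f)f)$. Taking infima over weak immersions $f:\Sigma\to\R^n$, define
\[
e(\Sigma):=\inf\Ecal(f),\qquad e(\Sigma,V):=\inf\{\Ecal(f):\Vcal(f)\leq V\}.
\]
\end{definition}

A round two-sphere in $N$ lies in a totally geodesic three-space, and the projection onto that space does not increase mass. Hence $\Vcal=V_*(a)$ on all round spheres.

For $S$ weakly embedded and $m\in\{1,2\}$, we write $S_k\to mS$ if the closed surfaces $S_k$ lie in a bounded subset of $\R^n$, have bounded $\Wcal$, and converge as varifolds to $S$ with multiplicity $m$.

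\begin{lemma}
\label{Lcont}
If $S_k\to S$, then $\Vcal(S_k)\to\Vcal(S)$. If $S_k\to2S$, then $\Vcal(S_k)\to0$.
\end{lemma}

\begin{proof}
By \eqref{Elower} the surfaces converge in Hausdorff distance. Thus $\Area(tS_k)\to m\Area(tS)$ whenever $tS\subset\Ball$, and $\lambda(S_k)$ tends to the solution $t$ of $m\Area(tS)=a$. By Theorem \ref{TWhite}, the cycles $\lambda(S_k)S_k$ converge in the flat norm, within a compact subset of $\Ball$, to $tS$ if $m=1$ and to $0$ if $m=2$. Finally $\Vol$ is continuous under such convergence, by the isoperimetric inequality and the bound $|\Vol(S')-\Vol(S'')|\leq\Vol(S'-S'')$.
\end{proof}

\begin{lemma}
\label{Lmob}
If $S$ is a closed $C^2$ embedded surface and $\Vcal(S)\leq V<V_*(a)$, then some M\"obius image of $S$ lies in $N$ and has area $a$ and volume $V$.
\end{lemma}

\begin{proof}
We argue as in \cite{KM}. Let $p$ approach $S$ along a normal line, within the unbounded component of $\R^n\setminus S$. The surfaces $(S-p)/\operatorname{dist}(p,S)$ converge locally to a plane at distance one from the origin. By \eqref{Eupper}, their inversions in the unit sphere converge to a round sphere. So $\Vcal$ tends to $V_*(a)$ along them.

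Composing with a linear reflection, which does not change $\Vcal$, makes these M\"obius maps preserve orientation. They can then be joined to the identity through M\"obius maps whose poles avoid $S$. Along such a path $\Vcal$ takes the value $V$, and we dilate by $\lambda$.
\end{proof}

\section{Branched doublings and their Willmore energy}
\label{Sdouble}

\begin{lemma}
\label{Ldouble}
Let $\Sigma$ be closed and non-orientable. For small $\eps>0$ there is a smoothly embedded surface $S_\eps\subset\R^4$ diffeomorphic to $\Sigma$ with $\Wcal(S_\eps)\leq8\pi-2\pi\eps^2$. As $\eps\searrow0$, we have $S_\eps\to2S$ for a round sphere $S$.
\end{lemma}

\begin{proof}
\emph{Step 1: the separation of the sheets.} For small $\rho>0$ put $R=2/\rho$ and
\[
y(r)=\zeta(r/\rho)\,r^2+(1-\zeta(\rho r))\,r .
\]
Then $y=r$ on $[0,\rho]$, $y=r^2$ on $[R,\infty)$, and $\int_0^R(y''-2)^2dr\leq C\rho$. Fix $\rho$ so that this integral is less than one. Since $\int_0^Ry''dr=2R-1$,
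\[
\int_0^R(y'')^2dr=\int_0^R(y''-2)^2dr+4R-4<4R-3 .
\]
For $z\in\C$ write $x=z^2=re^{i\theta}$, and let $u(z)=zy(r)/r$. As a two-valued function of $x$, we have $u=r^{-1/2}y\,e^{i\theta/2}$ and $\Delta u=r^{-1/2}y''e^{i\theta/2}$. Integrating over both sheets gives
\begin{align}
\label{Eu}
\frac14\int_{\rho<r<R}|\Delta u|^2dx<\pi(4R-3).
\end{align}
In two dimensions, functions that are constant near a given point are dense in $W^{2,2}$. We may therefore modify $u$ near $z=\pm1$, keeping \eqref{Eu}, so that its two values are constants $\pm c\neq0$ over a disc $D$ about $x=1$.

\emph{Step 2: the branched doubling.} Let $I(X)=X/|X|^2$ on $\C^2=\R^4$, and define
\[
P_\eps(z)=(z^2,\eps z),\qquad F_\eps(z)=\frac{(z^2,\eps u(z))}{1+\eps^2r\zeta(r)} .
\]
For $r\leq\rho$ we have $F_\eps=P_\eps$, which is a minimal immersion. For $r\geq R$ we have $F_\eps(z)=I(P_\eps(1/\bar z))$. So for small $\eps$, $F_\eps$ extends to a smooth immersion of $\C\cup\{\infty\}$ into $\R^4\cup\{\infty\}$ that passes once through $\infty$.

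The energy of the inversion of a minimal surface is the integral of $4|X^\perp|^2/|X|^4$ over that surface. The disc $P_\eps(\{|z|^2\leq s\})$ has area $\pi(2s^2+\eps^2s)$, and its boundary lies on the sphere $|X|^2=s^2+\eps^2s$. The monotonicity identity with $s=1/R$ gives
\[
\Wcal(F_\eps|_{r\geq R})=4\pi\Big(\frac{2s+\eps^2}{s+\eps^2}-1\Big)=\frac{4\pi}{1+\eps^2R}.
\]
On the fixed annulus $\rho\leq r\leq R$ we have $H=\eps(0,\Delta u)+O(\eps^2)$. With \eqref{Eu}, we obtain
\begin{align}
\label{EF}
\Wcal(F_\eps)\leq4\pi-3\pi\eps^2+O(\eps^3).
\end{align}

\emph{Step 3: bridges.} Write $\chi(\Sigma)=2-2j-i$ with $j\geq0$ and $i\in\{0,1\}$. Choose $j$ disjoint discs of radius $3\delta$ in $D$. Let $\tau$ be the small solution of $\tau\arccosh(\delta/\tau)=\eps|c|$, so that $\tau=o(\eps)$. Over each disc, with $t$ the distance to its center, replace the two flat sheets by the graphs of
\[
\pm\frac{c}{|c|}\Big((1-\zeta(t/\delta))\,\tau\arccosh\frac t\tau+\zeta(t/\delta)\,\eps|c|\Big),\qquad t\geq\tau .
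\]
We take the discs inside $\{r<1\}$, where the denominator of $F_\eps$ equals one. The new surface is a catenoid for $t\leq\delta$, and is within $O(\tau)$ of the flat sheets in $C^2$ for $t\geq\delta$. The added energy is $O(\tau^2)=o(\eps^2)$.

Each bridge lowers $\chi$ by two. The projection to the $x$-plane preserves the orientation of both sheets of $F_\eps$, while it has opposite signs on the two halves of an oriented catenoid. Hence the new surface is non-orientable if $j\geq1$.

\emph{Step 4: a cross-cap.} If $i=1$, put $\beta=\eps^2/4$ and
\[
M(z)=(M_1,M_2)=\big(z^2+\beta^2\bar z^{-2},\ \eps(z-\beta\bar z^{-1})\big).
\]
This map is harmonic, and it is conformal because
\[
\textstyle\sum_k\partial_zM_k\,\overline{\partial_{\bar z}M_k}=(\eps^2\beta-4\beta^2)z^{-2}=0.
\]
It is unbranched since $\partial_zM_2=\eps$, and it is invariant under the free involution $z\mapsto-\beta/\bar z$. The quotient is the minimal M\"obius band of \cite{Oliveira}; see also \cite{FS}.

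Replace $P_\eps$ on $\{r\leq\rho\}$ by $M$ on $\{\beta\leq r\leq\rho\}$, identifying $z$ with $-z$ on $\{r=\beta\}$, and cut off the terms containing $\beta$ in $\{\rho/2\leq r\leq\rho\}$. These terms are $O(\eps^3)$ in $C^2$ there, so the added energy is $O(\eps^6)$.

\emph{Step 5: closing up.} The resulting surface stays at distance at least $1/2$ from $(0,1)\in\C^2$, because its second component is $O(\eps)$ within $B_2(0)$. Invert it at $(0,1)$. This gives a closed immersed surface $S_\eps$ diffeomorphic to $\Sigma$, and \eqref{EF} yields $\Wcal(S_\eps)\leq8\pi-3\pi\eps^2+o(\eps^2)$. In particular $S_\eps$ is embedded.

Away from finitely many points, $S_\eps$ converges smoothly with two sheets to the inversion of $\C\times\{0\}$. No area concentrates at those points, by \eqref{Eupper}.
\end{proof}

\begin{corollary}
\label{C8pi}
For $\Sigma$ as in Theorem \ref{TMain} and every $V>0$, we have $e(\Sigma,V)+2\pi\chi(\Sigma)<8\pi$.
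\end{corollary}

\begin{proof}
For orientable $\Sigma$, Kusner-McGrath \cite[Section 5]{KM} construct smooth embeddings in $\R^3\subset\R^n$ with $\Wcal<8\pi$ that converge to $2\Sph^2$. For non-orientable $\Sigma$ use Lemma \ref{Ldouble}. In both cases $\Vcal\to0$ by Lemma \ref{Lcont}.
\end{proof}

\section{Connected sums and their Willmore energy}
\label{Ssum}

Let $S\subset N$ be weakly embedded, and let $U$ be a small closed ball centered on $S$. A \emph{modification of $S$ in $U$} is a closed weakly immersed surface $S'$, of any topological type, obtained by replacing a part of $S$ lying in $U$ by another piece lying in $U$. For a fixed small $t_0>0$, we measure its effect on the constraints by
\[
d(S'):=\Vol(S'-S)+\sup_{|t-1|\leq t_0}|\Area(tS')-\Area(tS)| .
\]
The energy estimate in the next lemma is due to Bauer-Kuwert \cite{BK}. We include a short proof, since we also need the bound on $d$.

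\begin{lemma}
\label{Lsum}
Let $S\subset N$ be a closed $C^3$ embedded surface with a non-umbilic point $x_0$, and let $U$ be a small ball about $x_0$. Let $S_1\subset\R^n$ be a closed smooth embedded surface that is not a round sphere. Then there are $c>0$ and, for small $\eps>0$, modifications $S_\eps\cong S\#S_1$ of $S$ in $U$ with
\[
\Ecal(S_\eps)=\Ecal(S)+\Ecal(S_1)-c\eps+O(\eps^{4/3}),\qquad d(S_\eps)=O(\eps^{4/3}).
\]
\end{lemma}

\begin{proof}
Use polar coordinates $(r,\theta)$ on $T_{x_0}S$. Near $x_0$, the surface $S$ is the graph of
\[
u=q+O(r^3),\qquad q=r^2(q_0+q_1\cos2\theta+q_2\sin2\theta),\qquad q_k\in\R^{n-2}.
\]
Let $\hat S$ be the inversion of $S_1$ at a non-umbilic point, so $\Wcal(\hat S)=\Wcal(S_1)-4\pi$. After a rigid motion, its end is the graph of
\[
w=P+O(r^{-1}),\qquad P=p_1\cos2\theta+p_2\sin2\theta .
\]
Both expansions may be differentiated twice. By rotating the coordinates and $\hat S$, we arrange that $q_1\neq0$ and $p_1\neq0$. Applying to $\hat S$ an orthogonal map of $\R^{n-2}$, and if necessary the reflection $\theta\mapsto-\theta$, we arrange that $p_1\cdot q_1>0$ and $p_2\cdot q_2\geq0$.

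Put $\rho=\eps^{2/3}$, $R=\eps^{1/3}$, $w_\eps(x)=\eps w(x/\eps)$, and
\[
\tilde u=\zeta(r/\rho)u,\qquad\tilde w=(1-\zeta(r/R))w_\eps,\qquad\varphi=\tilde u+\tilde w .
\]
Let $S_\eps$ consist of three parts: $\eps\hat S$ with its end over $\{r>\rho\}$ removed, the graph of $\varphi$ over $\{\rho\leq r\leq2R\}$, and $S$ with its disc over $\{r<2R\}$ removed.

The graph of a function $\psi$ with small gradient has $|H|^2d\sigma=(|\Delta\psi|^2+O(|D\psi|^2|D^2\psi|^2))dx$. Since
\[
|D\varphi|\leq C(r+\eps/r),\qquad|D^2\varphi|\leq C(1+\eps/r^2),
\]
the error terms for $\varphi$ and for the two removed graphs integrate to $O(R^4+\eps^4\rho^{-4})=O(\eps^{4/3})$. Cutting off $u$ changes $\int|\Delta u|^2$ by $O(\rho^2)$, and cutting off $w_\eps$ changes $\int|\Delta w_\eps|^2$ by $O(\eps^2R^{-2})$. Hence
\[
\Wcal(S_\eps)=\Wcal(S)+\Wcal(\hat S)+\frac12\int\Delta\tilde u\cdot\Delta\tilde w\,dx+O(\eps^{4/3}).
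\]

In the last integral, replacing $u$ by $q$ and $w_\eps$ by $\eps P$ causes an error $O(\eps R+\eps^2/\rho)=O(\eps^{4/3})$. The term containing $q_0$ vanishes after integration in $\theta$. The remaining part $q^\circ$ of $q$ is harmonic, and so is $\Delta P=-4P/r^2$. What is left is therefore
\begin{align*}
\eps\int_{\rho<r<2\rho}\Delta(\zeta(r/\rho)q^\circ)\cdot\Delta P\,dx
&=\eps\int_{r=2\rho}\big(\partial_rq^\circ\cdot\Delta P-q^\circ\cdot\partial_r\Delta P\big)ds\\
&=-16\pi\eps\,(p_1\cdot q_1+p_2\cdot q_2).
\end{align*}
Since $\chi(S\#S_1)=\chi(S)+\chi(S_1)-2$, this proves the energy estimate.

For the bound on $d$, observe that
\[
\int_{\rho<r<2R}\big(|\varphi-u|+|D\varphi|^2+|Du|^2\big)dx=O(\eps^{4/3}).
\]
This controls the difference of the areas of the two graphs, and also the mass of the vertical homotopy between them. The remaining parts, together with the inner wall of the homotopy, form a cycle of area $O(\rho^2)$. This cycle has a filling of mass $O(\rho^3)$.
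\end{proof}

\section{Regularity of minimizers}
\label{Sreg}

\begin{definition}
A weakly embedded closed surface $S$ with $\Wcal(S)<8\pi$ is \emph{minimizing} if $\Wcal(S)\leq\Wcal(f)$ for every weak immersion $f$ of the same surface with $\Vcal(f)\leq\Vcal(S)$.
\end{definition}

In this section $S$ is minimizing and is dilated so that $\lambda(S)=1$. We fix a filling $T$ of least mass, which exists and is rectifiable \cite{Fleming}. For a smooth vector field $X$ on $\R^n$, let $\Phi_s=\mathrm{id}+sX$. Denote by $\delta\Wcal(X)$, $\delta S(X)$ and $\delta T(X)$ the derivatives at $s=0$ of $\Wcal(\Phi_sS)$, $\Area(\Phi_sS)$ and $\Mass(\Phi_sT)$. The function
\[
m_X(s):=\Mass\big(\lambda(\Phi_sS)\,\Phi_sT\big)
\]
is smooth near $0$, and $\Vcal(\Phi_sS)\leq m_X(s)$ with equality at $s=0$. We have
\[
m_X'(0)=L(X):=\delta T(X)-c_0\,\delta S(X),
\]
where $c_0=\delta T(x)/\delta S(x)$ and $x$ is the position field.

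Minimality of $T$ gives $\Mass(T)\leq\Mass(\Phi_sT)+C|s|\int_S|X|d\sigma$ for small $s$ of either sign. So there is a bounded measurable vector field $\eta$ along $S$ with
\begin{align}
\label{Eeta}
\delta T(X)=\int_S\langle\eta,X\rangle_Nd\sigma_N,\qquad L(X)=\int_S\langle\eta+c_0H_N,X\rangle_Nd\sigma_N .
\end{align}

\begin{lemma}
\label{Lcorrect}
The following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item There is $\Lambda\geq0$ such that $\delta\Wcal=-\Lambda L$.
\item There is a vector field for which $\Vcal(\Phi_sS)<\Vcal(S)$ for all small $s>0$.
\item Each $x_0\in S$ is the center of a ball $U$ with the following property. If $S'$ is a modification of $S$ in $U$ and $d(S')$ is small enough, then there is a weak immersion $S''$ of the same surface as $S'$ with
\[
\Vcal(S'')\leq\Vcal(S),\qquad\Wcal(S'')\leq\Wcal(S')+Cd(S').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i), and at the same time find $k\in\{1,2\}$ and a field $Y$ vanishing near $x_0$ such that $\Phi_s=\mathrm{id}+sY$ satisfies, for small $s>0$,
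\begin{align}
\label{EY}
m_Y(s)\leq\Vcal(S)-cs^k,\qquad\Wcal(\Phi_sS)\leq\Wcal(S)+Cs^k .
\end{align}

Suppose that $L\neq0$. Whenever $L(X)<0$, the minimizing property gives $\delta\Wcal(X)\geq0$. This implies (i). By \eqref{Eeta} there is a field $Y$ vanishing near $x_0$ with $L(Y)<0$, and \eqref{EY} holds with $k=1$.

Suppose that $L=0$. Then the functional $J(\Psi)=\Mass(\Psi T)-c_0\Area(\Psi S)$ is stationary at the identity. Therefore
\[
Q(X):=m_X''(0)=D^2J(\tilde X,\tilde X),\qquad\tilde X=X-\frac{\delta S(X)}{\delta S(x)}\,x .
\]
The mass measure $\|T\|$ vanishes on $S$. So at almost every $x_1\in S$ we have $\|T\|(B_r(x_1))=o(r^2)$, and $S$ has an approximate tangent plane $\Pi$. Choose such a point $x_1\neq x_0$, a unit vector $\xi\perp\Pi$, and $\phi\in C_c^\infty(B_1)$ with $\phi(0)=1$. Let $Y=r\phi((x-x_1)/r)\xi$.

The Hessian of the mass of $T$ in the direction $Y$ is $o(r^2)$. The Hessian of the area of $S$ is $r^2\omega(x_1)^2\int_\Pi|\nabla^\Pi\phi|^2+o(r^2)$. Both $\delta S(Y)$ and $D^2J(Y,x)$ are $O(r^2)$, so replacing $Y$ by $\tilde Y$ contributes $O(r^4)$. As $c_0>0$, we get $Q(Y)<0$ for small $r$.

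If $Q(X)<0$, then $(\mathrm{id}+sX)S$ is a competitor for both signs of $s$, and so $\delta\Wcal(X)=0$. Applying this to $Y$ and to $Y+tX$, with $X$ arbitrary and $t$ small, shows that $\delta\Wcal=0$. Thus (i) holds with $\Lambda=0$, and \eqref{EY} holds with $k=2$.

Item (ii) follows from \eqref{EY}. For (iii), choose $U$ disjoint from $\spt Y$ and let $S''=\Phi_sS'$. Then
\begin{gather*}
\Wcal(S'')-\Wcal(S')=\Wcal(\Phi_sS)-\Wcal(S),\\
\Area(tS'')-\Area(t\Phi_sS)=\Area(tS')-\Area(tS).
\end{gather*}
It follows that $|\lambda(S'')-\lambda(\Phi_sS)|\leq Cd(S')$. Adding a minimal filling of $S'-S$ to $\Phi_sT$ gives a filling of $S''$. Hence $\Vcal(S'')\leq m_Y(s)+Cd(S')$, and it suffices to take $s^k$ to be a large multiple of $d(S')$.
\end{proof}

In particular, every modification $S'\cong S$ in $U$ with $d(S')$ small satisfies
\begin{align}
\label{Ealmost}
\Wcal(S)\leq\Wcal(S')+Cd(S').
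\end{align}

\begin{lemma}
\label{Lreg}
The surface $S$ is of class $W^{4,p}$ for all $p<\infty$, and it is smooth if $\delta\Wcal=0$. There is a closed set $Z\subset S$ of dimension at most one, empty if $n=3$, such that $S\setminus Z$ is smooth and $\eta$ is a unit normal field on $S\setminus Z$.
\end{lemma}

\begin{proof}
\emph{Step 1: decay of the energy.} We use Simon's biharmonic comparison \cite{Simon} in a conformal bi-Lipschitz chart $f$ given by Lemma \ref{Lsurface}. For small concentric discs $D_r$, let
\[
E(r)=\int_{D_r}|D^2f|^2,\qquad\eps^2=E(r)-E(r/2).
\]
Choose $\rho\in(r/2,r)$ such that $df|_{\partial D_\rho}$ is of class $W^{1,2}$, satisfies the bi-Lipschitz bounds, and has $\rho\int_{\partial D_\rho}|D^2f|^2\leq C\eps^2$.

Let $h$ be the biharmonic map on $D_\rho$ with $f-h\in W^{2,2}_0(D_\rho)$. Subtract an affine map and rescale to the unit disc. The boundary value and normal derivative of $h$ then have norm $O(\eps)$ in $W^{2,2}\times W^{1,2}$ of the circle. So $h$ has norm $O(\eps)$ in $W^{5/2,2}\subset C^1$. In the original scale this says
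\[
\int_{D_\rho}|D^2h|^2\leq C\eps^2,\qquad\operatorname{osc}dh\leq C\eps .
\]
For small $r$ the map $h$ is therefore an immersion. Replacing $f$ by $h$ on $D_\rho$ is a modification with $d\leq Cr^2$. By conformality and \eqref{Ealmost},
\[
\int_{D_\rho}|\Delta f|^2\leq C\Wcal(f|_{D_\rho})\leq C\eps^2+Cr^2 .
\]
Since $\|D^2(f-h)\|_{L^2}=\|\Delta(f-h)\|_{L^2}$, we conclude that
\[
E(r/2)\leq C\big(E(r)-E(r/2)\big)+Cr^2 .
\]
Iteration gives $E(r)\leq Cr^{2\alpha}$ for some $\alpha\in(0,1/2)$, locally uniformly in the center. By Morrey's lemma, $S$ is locally the graph of a function $u\in C^{1,\alpha}\cap W^{2,2}$ whose Hessian has the same decay.

\emph{Step 2: the equation.} For $\phi\in C^\infty_c$, the graph of $u+s\phi$ has
\[
d\leq C|s|\int(1+|D^2u|)|\phi|\,dx+O(s^2).
\]
By \eqref{Ealmost}, the first variation of $\Wcal$ in the direction $\phi$ is $\int F\cdot\phi\,dx$ for some $F$ with $|F|\leq C(1+|D^2u|)$. Lemma \ref{Lpde} gives $u\in W^{4,p}_{\mathrm{loc}}$, and it gives $u\in C^\infty$ if $F=0$.

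\emph{Step 3: the filling.} Let $Z$ be the set of points of $S$ near which $T$ is not a $C^{1,\alpha}$ submanifold with boundary $S$. It is closed. It is empty if $n=3$, since $T$ is then the enclosed region.

In general we use boundary monotonicity \cite{Allard} and stratification \cite{White97}. At every $x\in S$ outside a set of dimension at most one, $T$ has a tangent cone that is invariant under translations along $T_xS$. This cone minimizes mass modulo two and has boundary $T_xS$, so its cross-section is a length minimizing union of an odd number of distinct rays. Among any three rays, two meet at an angle less than $\pi$, and cutting that corner would reduce length. Hence there is only one ray, and $T$ has density $1/2$ at $x$. The boundary regularity theorem \cite{Allard,Bourni} states that such a point is not in $Z$.

On $S\setminus Z$, the field $\eta$ is the unit conormal of the minimal submanifold $T$. Suppose that $S\setminus Z$ is of class $C^{k,\alpha}$ with $k\geq3$. Boundary Schauder estimates show that $T$ is $C^{k,\alpha}$ up to $S\setminus Z$, so $\eta\in C^{k-1,\alpha}$. By \ref{Lcorrect}(i) and \eqref{Eeta} we have $F\in C^{k-2,\alpha}$, and Lemma \ref{Lpde} gives $u\in C^{k+1,\alpha}$. So $S\setminus Z$ is smooth.
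\end{proof}

\section{Compactness below $8\pi$}
\label{Scpt}

The following is a version of Simon's splitting argument \cite{Simon}. It needs neither orientability nor a minimizing property.

\begin{lemma}
\label{Lcpt}
Let $S_k\subset\R^n$ be smooth embedded surfaces diffeomorphic to $\Sigma$. Suppose that they lie in a bounded set, that their diameters are bounded below, and that $\limsup\Wcal(S_k)<8\pi$. Then along a subsequence, $S_k\to S_0$ for a weakly embedded closed surface $S_0$, and the measures $\frac12|A^\circ|^2d\sigma$ converge to a measure $\nu$. Moreover there are distinct points $x_1,\dots,x_l$ and closed surfaces $\Sigma_1,\dots,\Sigma_l$ with $\Sigma\cong S_0\#\Sigma_1\#\cdots\#\Sigma_l$ and
\[
\nu(\{x_i\})\geq e(\Sigma_i),\qquad\Ecal(S_0)+\sum_{i=1}^l\nu(\{x_i\})\leq\lim\Ecal(S_k).
\]
\end{lemma}

\begin{proof}
We pass to subsequences freely. By \eqref{Eupper}, \eqref{Elower}, Allard's compactness theorem and Theorem \ref{TWhite}, the $S_k$ converge to a nonzero cyclic integral varifold with $\Wcal<8\pi$. They converge to its support in Hausdorff distance, so the support is connected. Lemma \ref{Lsurface} now provides $S_0$.

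By Gauss-Bonnet, $\int_{S_k}|A|^2$ is bounded. We may assume that $|A|^2d\sigma$, $|A^\circ|^2d\sigma$ and $|H|^2d\sigma$ converge. Let $x_1,\dots,x_l$ be the points at which the limit of $|H|^2d\sigma$ has mass at least $\gamma/2$, where $\gamma$ is as in Theorem \ref{TBZ}.

\emph{Step 1: a good curve around $x_i$.} Let $\tilde S_k=(S_k-x_i)/r_k$. We can choose $r_k\to0$ so slowly that:
\begin{itemize}
\item $\tilde S_k$ converges locally, as a varifold and in Hausdorff distance, to a plane $\Pi$ of multiplicity one;
\item the integral of $|A|^2$ over $\tilde S_k\cap(B_8\setminus B_{1/8})$ tends to zero;
\item the masses of the three curvature measures on $\tilde S_k\cap B_{1/8}$ tend to the masses of their limits at $x_i$.
\end{itemize}
Let $p$ be the orthogonal projection onto $\Pi$. For $1<t<2$, let $\Gamma_t=\tilde S_k\cap B_4\cap\{|p|=t\}$. By Theorem \ref{TWhite}, the restriction of $p$ to $\tilde S_k\cap B_4$ has odd degree over the disc of radius $3$. So for every regular value $t$, some component $\Gamma$ of $\Gamma_t$ projects onto the circle of radius $t$, and has length at least $2\pi t$. By the coarea formula we can choose $t=t_k$ with
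\[
|\Gamma_t|=2\pi t+o(1),\qquad\int_{\Gamma_t}\big(|A|^2+|T_x\tilde S_k-\Pi|^2\big)ds=o(1).
\]
The tangent planes along $\Gamma$ therefore converge uniformly to $\Pi$. So near $\Gamma$ the surface is the graph of a function $u$ defined near the circle of radius $t$. On this circle, $u$ and $Du$ tend to zero in $W^{1,2}$.

The other components of $\Gamma_t$ have total length $o(1)$. Theorem \ref{TBZ} applies at a fixed scale along $\Gamma_t$, so they bound small discs in $\tilde S_k$. As $\Gamma_t$ is a boundary modulo two, $\Gamma$ separates $\tilde S_k$. The inner part lies in $B_3$, and the outer part avoids $B_{1/2}$.

\emph{Step 2: cutting and capping.} By the trace theorem, there is a function $h$ on $\Pi$, supported in the disc of radius $3$, that agrees with $u$ to first order on the circle and tends to zero in $W^{5/2,2}\subset W^{2,2}\cap C^1$.

Attach to the inner part the graph of $h$ outside the circle. The result is flat outside a compact set. After an inversion it is a weak immersion of a closed surface $\Sigma_i$, with $\Ecal\to\nu(\{x_i\})$. Only finitely many topological types can occur, so we may assume that $\Sigma_i$ is independent of $k$. Hence $e(\Sigma_i)\leq\nu(\{x_i\})$.

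Attach to the outer part the graph of $h$ inside the circle, and scale back. Doing this at each $x_i$ gives a closed surface $S_k'$ with $\Sigma\cong S_k'\#\Sigma_1\#\cdots\#\Sigma_l$ and
\[
\Wcal(S_k')\leq\Wcal(S_k)+o(1),\qquad\Ecal(S_k')=\Ecal(S_k)-\sum_i\nu(\{x_i\})+o(1).
\]
In particular $S_k'$ is weakly embedded, and $S_k'\to S_0$.

\emph{Step 3: the topology of the limit.} For the surfaces $S_k'$, the limit of $|H|^2d\sigma$ has no atom of mass $\gamma/2$ or more. Also $S_0$ has density one everywhere. So Theorem \ref{TBZ} applies to $S_0$, and to $S_k'$ for large $k$, on a finite cover by balls whose radii do not depend on $k$. Thus in all these surfaces, every ball of radius $s\leq s_0$ can be contracted within the concentric ball of radius $Cs$, with $s_0$ and $C$ independent of $k$.

Compact spaces of bounded dimension with a common local contractibility bound are homotopy equivalent once they are sufficiently close in Hausdorff distance \cite{Petersen}. Hence $S_k'\cong S_0$ for large $k$. Lower semicontinuity of $\Wcal$ then gives $\Ecal(S_0)\leq\lim\Ecal(S_k')$.
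\end{proof}

\section{Proofs of the Theorems}
\label{Sproof}

\begin{proof}[Proof of Theorem \ref{TFree}]
The infimum is less than $8\pi$ by Corollary \ref{C8pi}. By Lemma \ref{Lreg}, a weak immersion attaining $e(\Sigma)$ has smooth embedded image. We show that $e(\Sigma)$ is attained, by induction on $2-\chi(\Sigma)$. The case of the sphere is clear, so assume that $\Sigma$ is not a sphere. Then $e(\Sigma)\geq4\pi-2\pi\chi(\Sigma)>0$.

Take a minimizing sequence of smooth embedded surfaces, regarded as surfaces in $\Sph^n$. By Hersch's balancing argument (see \cite{LY}), we can apply M\"obius maps so that the measures $|A^\circ|^2d\sigma$ have center of mass $0\in\R^{n+1}$. Then no limit of these measures is concentrated at one point, and the diameters are bounded below.

The spherical areas are at most $8\pi$. By \eqref{Elower}, a surface in the sequence that is $s$-dense in $\Sph^n$ has area at least $cs^{2-n}$. So each surface misses a ball of a fixed radius. We rotate the center of this ball to the north pole, project stereographically, and apply Lemma \ref{Lcpt}. This gives
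\[
e(S_0)+\sum_ie(\Sigma_i)\leq\Ecal(S_0)+\sum_i\nu(\{x_i\})\leq e(\Sigma)=\nu(\R^n).
\]

Suppose that at least two of $S_0,\Sigma_1,\dots,\Sigma_l$ are not spheres. By induction, every proper partial sum of the non-spherical ones has a smooth minimizer. Repeated use of Lemma \ref{Lsum} then gives $e(\Sigma)<e(S_0)+\sum_ie(\Sigma_i)$, a contradiction. If some $\Sigma_i$ is diffeomorphic to $\Sigma$, then $\nu$ is concentrated at $x_i$, which we have excluded. So $S_0\cong\Sigma$ and $\Ecal(S_0)=e(\Sigma)$.
\end{proof}

Together with Lemma \ref{Lsum}, this shows that $e$ is subadditive under connected sums.

\begin{proof}[Proof of Theorem \ref{TMain}]
We first show that $e(\Sigma,V)$ is attained, again by induction on $2-\chi(\Sigma)$. By approximation and Lemma \ref{Lcont}, there are smooth immersed surfaces $S_k\cong\Sigma$ with
\begin{align}
\label{Eseq}
\limsup\Vcal(S_k)\leq V,\qquad\lim\Ecal(S_k)\leq e(\Sigma,V).
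\end{align}
By Corollary \ref{C8pi} we have $\lim\Wcal(S_k)<8\pi$, so we may assume that they are embedded. Dilate them to have area $a$, and move them by isometries of $N$ so that they contain the origin. Their diameters in $N$ are bounded above by \eqref{Elower} and the homogeneity of $N$, and bounded below by \eqref{Eupper}.

Lemmas \ref{Lcpt} and \ref{Lcont} and the subadditivity of $e$ give a weakly embedded surface $S_0$, of topological type $\Sigma_0$, and a closed surface $\Sigma'$ such that
\[
\Sigma\cong\Sigma_0\#\Sigma',\qquad\Vcal(S_0)\leq V,\qquad\Ecal(S_0)+e(\Sigma')\leq\lim\Ecal(S_k).
\]

Suppose that $\Sigma'$ is not a sphere. By induction $e(\Sigma_0,V)$ is attained by a surface $S$, which we take to have area $a$. It is minimizing, so it is $C^3$ by Lemma \ref{Lreg}. It is not round, since $\Vcal(S)<V_*(a)$, so it has a non-umbilic point. At that point, use Lemma \ref{Lsum} to attach the minimizer for $\Sigma'$ given by Theorem \ref{TFree}. Then restore the constraint by \ref{Lcorrect}(iii). For small $\eps$ we obtain
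\[
e(\Sigma,V)\leq e(\Sigma_0,V)+e(\Sigma')-c\eps+C\eps^{4/3}<\Ecal(S_0)+e(\Sigma')\leq e(\Sigma,V),
\]
which is absurd. Therefore $S_0\cong\Sigma$, and
\begin{align}
\label{Elim}
e(\Sigma,V)=\Ecal(S_0)=\lim\Ecal(S_k).
\end{align}
This completes the induction.

By Lemmas \ref{Lreg} and \ref{Lmob}, a M\"obius image of $S_0$ is a $C^3$ embedded surface in $N$ with area $a$ and volume exactly $V$. It attains $e(\Sigma,V)$, so it minimizes $\Wcal$ in the class of the theorem, and its energy is less than $8\pi$. Every other minimizer in that class also attains $e(\Sigma,V)$. It is therefore minimizing in the sense of Section \ref{Sreg}, and Lemma \ref{Lreg} gives the stated regularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TSharp}]
Let $\beta(V)=e(\Sigma,V)+2\pi\chi(\Sigma)$ be the minimum in Theorem \ref{TMain}. It is a nonincreasing function of $V$.

\emph{Step 1: a $C^4$ minimizer is a Willmore surface.} Suppose that a minimizer $S$ is of class $C^4$ and that $\Lambda>0$ in \ref{Lcorrect}(i). Then $\delta\Wcal$ is represented by a continuous vector field. By \eqref{Eeta}, $\eta$ agrees almost everywhere with a continuous field along $S$. By Lemma \ref{Lreg}, this field is a unit normal almost everywhere, hence everywhere. So the normal Euler number of $S$ is zero.

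However, Whitney's congruence (see \cite{Massey}) states that the normal Euler number of a closed surface embedded in $\R^4$ is congruent to $2\chi$ modulo $4$. This contradicts the assumption that $\chi$ is odd. Thus $\delta\Wcal=0$, and $S$ is a smooth Willmore surface.

\emph{Step 2: the range of $\beta$.} By \ref{Lcorrect}(ii), a minimizer can be deformed so that $\Vcal<V$, at arbitrarily small cost in energy. So $\beta$ is continuous from the left. Smoothing the deformed surface and applying Lemma \ref{Lmob} also shows that $\beta(V)$ is the infimum over smooth embedded surfaces of area $a$ and volume $V$. Since \eqref{Elim} holds for every sequence satisfying \eqref{Eseq}, $\beta$ is continuous from the right.

Furthermore $\beta(V)\to8\pi$ as $V\searrow0$. Otherwise, normalizing as in the previous proof, Lemmas \ref{Lcpt} and \ref{Lcont} would give a weakly embedded surface with a filling of zero mass, which is impossible. Hence for every $V_0>0$, the set $\beta((0,V_0))$ contains an interval of the form $(8\pi-\delta,8\pi)$.

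\emph{Step 3: critical values.} By the \L ojasiewicz-Simon inequality of \cite{CFS}, each Willmore immersion of a closed surface has a neighborhood in which all Willmore immersions have the same energy. The space of smooth immersions is second countable. So $\Wcal$ has only countably many critical values on the orientable double cover of $\Sigma$, and hence on $\Sigma$. By Step 2 there are arbitrarily small $V$ for which $\beta(V)$ is not one of them. By Step 1, no minimizer for such a $V$ is of class $C^4$.

Finally, every Willmore two-sphere in $\Sph^4$ has energy in $4\pi\mathbb N$ \cite{Montiel}. So a Willmore projective plane has energy in $2\pi\mathbb N$, whereas $\beta(V)\in(6\pi,8\pi)$ for all small $V$.
\end{proof}

\begin{remark}
The obstruction in Step 1 is absent for orientable surfaces. We do not know whether orientable minimizers are smooth everywhere when $n\geq4$, or whether they always lie in a three-dimensional sphere or affine subspace.
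\end{remark}

\appendix
\section{Elliptic estimates on a graph}
\label{Spde}

\begin{lemma}
\label{Lpde}
Let $u\in C^{1,\alpha}\cap W^{2,2}(D,\R^{n-2})$ on a disc $D$, where $0<\alpha<1/2$, and suppose that $\int_{D_r}|D^2u|^2\leq Cr^{2\alpha}$ for all discs $D_r\subset D$. Suppose that for every $\phi\in C_c^\infty(D,\R^{n-2})$,
\[
\frac{d}{ds}\Big|_{s=0}\Wcal(\operatorname{graph}(u+s\phi))=\int F\cdot\phi\,dx,\qquad\text{where }|F|\leq C(1+|D^2u|).
\]
Then $u\in W^{4,p}_{\mathrm{loc}}$ for all $p<\infty$. If moreover $u\in C^{k,\alpha}$ and $F\in C^{k-2,\alpha}$ for some $k\geq3$, then $u\in C^{k+1,\alpha}_{\mathrm{loc}}$.
\end{lemma}

\begin{proof}
We shrink $D$ whenever needed. Let $g$ be the induced metric and $\Lcal=g^{ij}D_{ij}$. The mean curvature vector is the normal part of $(0,\Lcal u)$. So $\Wcal=\frac12\int G(Du)\Lcal u\cdot\Lcal u\,dx$ for a smooth, symmetric, positive definite matrix function $G$. With $h=G(Du)\Lcal u$, the hypothesis becomes
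\begin{align}
\label{Eweak}
\int h\cdot\Lcal\phi\,dx=\int(b\cdot D\phi+F\cdot\phi)\,dx ,
\end{align}
where $b$ is quadratic in $D^2u$, with coefficients depending smoothly on $Du$.

Let $K=|x|^{-1}*(|b|1_D)$. We claim that if $K\in L^p(D)$ with $2<p<\infty$, then $u\in W^{2,p}_{\mathrm{loc}}$. Given $\psi\in C^\infty_c(D)$, solve $\Lcal\varphi=\psi$ with zero boundary values. Then $\varphi\in C^{2,\alpha}$, and for the dual exponent $p'$,
\[
\|D^2\varphi\|_{p'}+\|D\varphi\|_2+\|\varphi\|_\infty\leq C\|\psi\|_{p'} .
\]
Test \eqref{Eweak} with $\phi=\xi\varphi$, where $\xi$ is a cutoff function. Since $\int|b||D\phi|\leq C\int K|D^2\phi|$ and $h,F\in L^2$, we obtain $|\int\xi h\cdot\psi|\leq C\|\psi\|_{p'}$. Thus $\Lcal u\in L^p_{\mathrm{loc}}$, which proves the claim.

The convolution of $|b|1_D$ with $2^j1_{\{|x|<2^{-j}\}}$ has $L^1$ norm at most $C2^{-j}$ and $L^\infty$ norm at most $C2^{j(1-2\alpha)}$. Interpolating and summing over $j\geq0$ shows that $K\in L^p$ whenever $(1-2\alpha)(p-1)<1$. So $u\in W^{2,p}$ for some $p>2$. If $2<p<4$, then $b\in L^{p/2}$, and so $K\in L^{2p/(4-p)}$ by the Hardy-Littlewood-Sobolev inequality. Iterating the claim gives $u\in W^{2,p}$ for all finite $p$.

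Now $g^{ij}\in W^{1,p}$, and \eqref{Eweak} is the very weak form of
\[
D_i(g^{ij}D_jh)=\operatorname{div}\tilde b+F,
\]
where $\tilde b$ has the same structure as $b$. The function $\xi h$ satisfies an equation with the same operator and with right side in $W^{-1,p}$. By duality it coincides with the $W^{1,p}_0$ solution of that equation. Hence $h\in W^{1,p}$, and the relation $\Lcal u=G(Du)^{-1}h$ gives $u\in W^{3,p}$. Then $\tilde b\in W^{1,p}$, so $h\in W^{2,p}$ and $u\in W^{4,p}$.

Under the last hypothesis of the lemma we have $\tilde b\in C^{k-2,\alpha}$. Schauder estimates then give $h\in C^{k-1,\alpha}$ and $u\in C^{k+1,\alpha}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Allard} W.~K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. \textbf{101} (1975).

\bibitem{AA} W.~K. Allard and F.~J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. \textbf{34} (1976).

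\bibitem{Almgren} F.~J. Almgren, \emph{Optimal isoperimetric inequalities}, Indiana Univ. Math. J. \textbf{35} (1986).

\bibitem{BK} M.~Bauer and E.~Kuwert, \emph{Existence of minimizing Willmore surfaces of prescribed genus}, Int. Math. Res. Not. (2003).

\bibitem{BZ} Y.~Bi and J.~Zhou, \emph{Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition}, arXiv:2212.03043.

\bibitem{Bourni} T.~Bourni, \emph{Allard-type boundary regularity for $C^{1,\alpha}$ boundaries}, Adv. Calc. Var. \textbf{9} (2016).

\bibitem{BHM} P.~Breuning, J.~Hirsch and E.~M\"ader-Baumdicker, \emph{Existence of minimizing Willmore Klein bottles in Euclidean four-space}, Geom. Topol. \textbf{21} (2017).

\bibitem{Canham} P.~B. Canham, \emph{The minimum energy of bending as a possible explanation of the biconcave shape of the human red blood cell}, J. Theoret. Biol. \textbf{26} (1970).

\bibitem{CFS} R.~Chill, E.~Fa\v{s}angov\'a and R.~Sch\"atzle, \emph{Willmore blowups are never compact}, Duke Math. J. \textbf{147} (2009).

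\bibitem{Fleming} W.~H. Fleming, \emph{Flat chains over a finite coefficient group}, Trans. Amer. Math. Soc. \textbf{121} (1966).

\bibitem{FS} A.~Fraser and R.~Schoen, \emph{Sharp eigenvalue bounds and minimal surfaces in the ball}, Invent. Math. \textbf{203} (2016).

\bibitem{HH} L.~Heller and S.~Heller, \emph{Free and constrained Willmore minimizers of high genus in the 3-sphere}, arXiv:2612.20883.

\bibitem{KMR} L.~G.~A. Keller, A.~Mondino and T.~Rivi\`ere, \emph{Embedded surfaces of arbitrary genus minimizing the Willmore energy under isoperimetric constraint}, Arch. Ration. Mech. Anal. \textbf{212} (2014).

\bibitem{Kusner} R.~Kusner, \emph{Estimates for the biharmonic energy on unbounded planar domains, and the existence of surfaces of every genus that minimize the squared-mean-curvature integral}, in: Elliptic and Parabolic Methods in Geometry, A K Peters, 1996.

\bibitem{KM} R.~Kusner and P.~McGrath, \emph{On the Canham problem: bending energy minimizers for any genus and isoperimetric ratio}, Arch. Ration. Mech. Anal. \textbf{247} (2023); arXiv:2104.10045.

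\bibitem{KL} E.~Kuwert and Y.~Li, \emph{$W^{2,2}$-conformal immersions of a closed Riemann surface into $\R^n$}, Comm. Anal. Geom. \textbf{20} (2012).

\bibitem{KL2} E.~Kuwert and Y.~Li, \emph{Asymptotics of Willmore minimizers with prescribed small isoperimetric ratio}, SIAM J. Math. Anal. \textbf{50} (2018).

\bibitem{KS} E.~Kuwert and R.~Sch\"atzle, \emph{Removability of point singularities of Willmore surfaces}, Ann. of Math. \textbf{160} (2004).

\bibitem{LY} P.~Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982).

\bibitem{Massey} W.~S. Massey, \emph{Proof of a conjecture of Whitney}, Pacific J. Math. \textbf{31} (1969).

\bibitem{MS} A.~Mondino and C.~Scharrer, \emph{A strict inequality for the minimization of the Willmore functional under isoperimetric constraint}, Adv. Calc. Var. \textbf{16} (2023).

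\bibitem{Montiel} S.~Montiel, \emph{Willmore two-spheres in the four-sphere}, Trans. Amer. Math. Soc. \textbf{352} (2000).

\bibitem{Oliveira} M.~E.~G.~G. de Oliveira, \emph{Some new examples of nonorientable minimal surfaces}, Proc. Amer. Math. Soc. \textbf{98} (1986).

\bibitem{Petersen} P.~Petersen, \emph{A finiteness theorem for metric spaces}, J. Differential Geom. \textbf{31} (1990).

\bibitem{RS} F.~Rupp and C.~Scharrer, \emph{Global regularity of integral 2-varifolds with square integrable mean curvature}, arXiv:2404.12136.

\bibitem{Scharrer} C.~Scharrer, \emph{Embedded Delaunay tori and their Willmore energy}, Nonlinear Anal. \textbf{223} (2022).

\bibitem{SSW} C.~Scharrer, M.~Schlierf and A.~West, \emph{Bubble classification of immersions at the boundary of the moduli space with $8\pi$ Willmore energy}, arXiv:2604.05932.

\bibitem{SW} C.~Scharrer and A.~West, \emph{On the minimization of the Willmore energy under a constraint on total mean curvature and area}, arXiv:2403.14579.

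\bibitem{Schygulla} J.~Schygulla, \emph{Willmore minimizers with prescribed isoperimetric ratio}, Arch. Ration. Mech. Anal. \textbf{203} (2012).

\bibitem{Simon} L.~Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. \textbf{1} (1993).

\bibitem{White97} B.~White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997).

\bibitem{White09} B.~White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. \textbf{148} (2009).

\end{thebibliography}

\end{document}
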